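\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Cy}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Xc}{\mathcal X}
\newcommand{\db}{\overline\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\RE}{Re}
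\DeclareMathOperator{\IM}{Im}

\title[Strong unique continuation with gradient potentials]
{The sharp threshold for strong unique continuation with gradient potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\ge3$, and let $w_j$ be the $L^d$ norm of $W$ on the annulus $e^{-j-1}\le|x|<e^{-j}$ in $\R^d$. We prove that the condition $\sum w_j^q<\infty$ implies strong unique continuation at the origin for $|\Delta u|\le W|\nabla u|$ if and only if $q\le q_d$, where $q_d=\frac{2d}{d-2}$ for $d\le6$ and $q_d=\frac d{d-4}$ for $d\ge6$. This closes the gap between the theorem of Koch and Tataru ($q=1$) and the counterexample of Wolff ($q=d\ge5$). Uniqueness holds for vector-valued solutions, Lipschitz principal parts and $L^{d/2}$ potentials, while the counterexamples are smooth real functions. As a consequence, the inequality $|\db u|+|\db^{*}u|\le W|u|$ for $(0,1)$-forms in $\C^n$, $n\ge3$, has strong unique continuation for all $W$ with $W^{2n}\log^\alpha(e+W)\in L^1_{\loc}$ exactly when $\alpha\ge2n-5$.
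\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{defn}
Let $\Omega\subset\R^d$ be open and connected. A function $u\in L^2_\loc(\Omega)$ is \emph{flat} at $x_0\in\Omega$ if $\int_{B(x_0,r)}|u|^2=O(r^N)$ as $r\to0$, for every $N$. A differential inequality has the \emph{strong unique continuation property} (SUCP) if no solution other than $0$ is flat at a point.
\end{defn}

We always assume $d\ge3$, and we set
\[
p=\frac{2d}{d+2},\quad p'=\frac{2d}{d-2},\quad
\gamma=\max\Big\{\frac{d-2}2,\,d-4\Big\},\quad q_d=\frac d\gamma,\quad
A_j=\{e^{-j-1}\le|x|<e^{-j}\}.
\]
Our aim is to determine how singular a gradient potential $W$ can be before SUCP is lost. The model is $|\Delta u|\le W|\nabla u|$. More generally, we consider weak solutions $u:\Omega\to\C^m$ of
\begin{equation}\label{eq}
\dv(g\nabla u)=f+\dv F,\qquad |f|\le V|u|+W|\nabla u|,\qquad |F|\le W|u|,
\end{equation}
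where $g$ is a real, symmetric, positive definite, locally Lipschitz matrix, and $V\in L^{d/2}_\loc(\Omega)$. If $0\in\Omega$, the size of $W$ at the origin is measured by the scale-invariant numbers
\[
w_j=\|W\|_{L^d(A_j)},\qquad j\text{ large}.
\]

\begin{thm}\label{Thm::main}
The critical summability exponent for the sequence $(w_j)$ is $q_d$. More precisely:
\begin{enumerate}[(i)]
\item Let $0\in\Omega$ and $W\in L^d_\loc(\Omega\setminus\{0\})$. Assume that $\sum_jw_j^{q_d}<\infty$, or only that
\begin{equation}\label{weak}
\limsup_{\lambda\to0}\ \lambda^{q_d}\,\#\{j:w_j>\lambda\}<c_*,
\end{equation}
where $c_*>0$ depends on $d$, $m$ and $g(0)$. If $u\in W^{1,2}_\loc(\Omega;\C^m)$ satisfies \eqref{eq} in $\Omega\setminus\{0\}$ and is flat at $0$, then $u\equiv0$.
\item On a ball centered at $0\in\R^d$ there is a real-valued $C^\infty$ function $u\not\equiv0$, flat at $0$, such that $|\Delta u|\le W|\nabla u|$ with
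\[
W\le C|x|^{-2},\qquad w_j\le C\,j^{-1/q_d}(\log j)^5 .
\]
In particular $\sum_jw_j^q<\infty$ for every $q>q_d$.
\end{enumerate}
\end{thm}

For $d=3,4,5,6,7,8$ the exponent $q_d$ equals $6,4,\frac{10}3,3,\frac73,2$, and it tends to $1$ as $d\to\infty$. The theorem also gives a sharp condition which does not single out a point.

\begin{cor}\label{Cor::log}
Let $d\ge4$ and $\alpha\ge0$. Then $W^{1,2}_\loc$ solutions of \eqref{eq} have SUCP for all $g,V$ as above and all $W$ with $W^d\log^\alpha(e+W)\in L^1_\loc$ if and only if $\alpha\ge\max\{\frac d2-2,\,d-5\}$.
\end{cor}

\begin{cor}\label{Cor::forms}
Let $\Omega\subset\C^n$, $n\ge2$, and let $u\in W^{1,2}_\loc$ be a $\C^m$-valued $(0,k)$-form with
\[
|\db u|+|\db^{*}u|\le W|u|,\qquad W^{2n}\log^\alpha(e+W)\in L^1_\loc(\Omega).
\]
If $\alpha\ge\max\{0,2n-5\}$ and $u$ is flat at a point, then $u\equiv0$. If $0\le\alpha<2n-5$, this fails already for $k=m=1$.
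\end{cor}

For $g=I$ and $W=0$, SUCP is the theorem of Jerison and Kenig \cite{JK85}. Gradient terms are harder, because the corresponding scale-invariant Carleman inequality is false; see \cite{Jer86} and the survey \cite{Wol93}. Wolff proved SUCP for $|\Delta u|\le W|\nabla u|$ when $W\in L^{\max\{d,(3d-4)/2\}}_\loc$ \cite{Wol90}, and unique continuation from open sets when $W\in L^d_\loc$ \cite{Wol92}. He then showed that $W\in L^d$, which is the case $q=d$, does not give SUCP when $d\ge5$ \cite{Wol94}. The result closest to ours is that of Koch and Tataru \cite{KT01}. They proved SUCP under a condition of the type \eqref{weak} with exponent $1$ in place of $q_d$; they also allow $g$ and $V$ to be slightly more singular at the origin than we do. To our knowledge the optimal exponent was not known. For $4\le d\le6$, part (ii) may be regarded as a quantitative variant of Wolff's example. For $d\ge7$ it uses a much larger potential on a much thinner set.

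The same problem for $|\db u|\le W|u|$ in $\C^n$ was studied by Shi \cite{Shi24}, who adapted the method of \cite{Wol90} and asked whether $W\in L^{2n}_\loc$ is enough. After partial results of Pan and Zhang \cite{PZ24}, this was confirmed by Shao, Shi and Wu \cite{SSW26}. These last two papers restrict $u$ to complex lines, which works for functions but not for forms of higher degree. Corollary \ref{Cor::forms} gives the answer for the $\db$-complex as a whole. Theorem \ref{Thm::main} (i) applies in the same way to $|Du|\le W|u|$ for every constant coefficient Dirac operator $D$.

The proof of (i) starts from two devices of Wolff. One is the osculation of a convex weight by power weights \cite{Wol90}. The other is his lemma on exponentially tilted measures \cite{Wol92}, which Koch and Tataru combined with convexified radial weights. The lemma produces disjoint sets $E$ on which the weighted solution concentrates. Earlier arguments bound the gradient on $E$ in terms of the measure of $E$. We use covering numbers instead. If $\varphi$ is a suitable perturbation of size $\kappa$ of $-\tau\log|x|$, and $E$ is covered by $K$ balls of radius $1/\kappa$, we prove for $u$ supported in a fixed annulus that
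\[
\|e^\varphi\nabla u\|_{L^2(E)}\lesssim\big(K(\tau/\kappa)^{\gamma}\big)^{1/d}\,\|e^\varphi\Delta u\|_{L^p}.
\]
It follows that the local order of vanishing of a solution can rise from $\tau$ to $\tau+\kappa$ on $A_j$ only if $\int W^d\gtrsim(\kappa/\tau)^\gamma$ nearby. For a flat solution the relative increments $\kappa/\tau$ have a divergent sum, and this gives (i).

The change at $d=6$ has a simple heuristic explanation, which the proofs do not use. A wave packet of frequency $\tau$ lives on a box with two sides $\ell$ and $d-2$ sides $(\ell/\tau)^{1/2}$. Altering it contributes $(\tau\ell)^{-(d-2)/2}$ to $\int W^d$. For $\kappa^{-1}\le\ell\le\tau\kappa^{-2}$, about $(\kappa\ell)^2$ packets must be altered to raise the frequency by $\kappa$. The total is proportional to $\ell^{(6-d)/2}$, so short packets are cheapest if $d<6$ and long ones if $d>6$. In the proof of (ii) we line a two-dimensional plane with such packets, and use them to hide the singularity of an almost harmonic flat function.

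Two problems are left open.

\begin{ques}
Can the factor $(\log j)^5$ be removed from Theorem \ref{Thm::main} (ii)? This would show that the constant $c_*$ cannot be taken arbitrarily large.
\end{ques}

\begin{ques}
For $d\ge5$, does $\Delta u+b\cdot\nabla u=0$ have SUCP if $b\in L^d_\loc$ is real and divergence free?
\end{ques}

The notation $X\lesssim Y$ stands for $X\le CY$ with $C$ depending only on $d$ and $m$, and $X\approx Y$ stands for $X\lesssim Y\lesssim X$. Small positive constants are called $c$. We abbreviate $\|\cdot\|_{L^s}$ to $\|\cdot\|_s$, and put
\[
[u]_\tau=\tau|u|/|x|+|\nabla u| .
\]

\section{Spectral projections on the cylinder}

We identify $\R^d\setminus\{0\}$ with $\Cy=\R\times S^{d-1}$ by $x=e^{-t}\omega$. In this section, norms and balls refer to the product metric. Let $\Lambda$ act as $k+\frac{d-2}2$ on spherical harmonics of degree $k$, and let
\[
\T=\big\{\tau\ge2:\ \tau-\tfrac{d-1}2\in\Z\big\}.
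\]
Fix $\tau\in\T$, so that $|\Lambda-\tau|\ge\frac12$. For $\lambda=1,2,4,\dots$ with $\lambda\le\tau$, define the orthogonal projections
\[
\Pi_\lambda=1_{[\lambda/2,\lambda)}\big(|D_t|+|\Lambda-\tau|\big),\qquad \Pi_\infty=I-\sum_{\lambda\le\tau}\Pi_\lambda .
\]
Let $Zv$ be the vector formed by $\tau v$, $\partial_tv$, and the derivatives of $v$ along the rotation fields $x_a\partial_b-x_b\partial_a$, $a<b$. Then $|Zv|^2=\tau^2|v|^2+|\nabla_\Cy v|^2$, the operator $Z$ commutes with the projections, and $\|Z\Pi_\lambda v\|_2\lesssim\tau\|\Pi_\lambda v\|_2$.

We need two estimates of Sogge. If $Y$ is a spherical harmonic of degree $k$ and $B\subset S^{d-1}$ is a ball of radius $\rho$, then
\begin{equation}\label{sogge}
\|Y\|_{L^{p'}(S^{d-1})}\lesssim(1+k)^{1/p'}\|Y\|_2,\qquad \|Y\|_{L^2(B)}\lesssim\rho^{1/2}\|Y\|_2 .
\end{equation}
The first is in \cite{Sog86}. The second is \cite[(4.1)]{Sog16} if $\rho\gtrsim(1+k)^{-1}$. For smaller $\rho$ it follows from $\|Y\|_\infty\lesssim(1+k)^{(d-2)/2}\|Y\|_2$.

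\begin{lemma}\label{Lem::proj}
Let $v=\Pi_\lambda v$ with $\lambda\le\tau$, and let $B\subset\Cy$ be a ball of radius $\rho$. Then
\[
\|v\|_{p'}\lesssim\lambda^{1/p}\tau^{1/p'}\|v\|_2,\qquad \|v\|_{L^2(B)}\lesssim\lambda\rho\,\|v\|_2 .
\]
\end{lemma}

\begin{proof}
The expansion $v=\sum v_k$ in spherical harmonics has $O(\lambda)$ terms, all with $k\le2\tau$. Hence $\sum\|v_k\|_2\lesssim\lambda^{1/2}\|v\|_2$. Each $v_k$ has $t$-frequency at most $\lambda$, so $\|v_k\|_{L^s_tL^2_\omega}\lesssim\lambda^{1/2-1/s}\|v_k\|_2$ for $2\le s\le\infty$. Taking $s=p'$ and $s=\infty$ and using \eqref{sogge}, we get
\[
\|v_k\|_{p'}\lesssim\lambda^{1/d}\tau^{1/p'}\|v_k\|_2,\qquad \|v_k\|_{L^2(B)}\lesssim\lambda^{1/2}\rho\,\|v_k\|_2 .
\]
Now sum in $k$, noting that $\frac12+\frac1d=\frac1p$.
\end{proof}

For measurable $E\subset\Cy$, let $L(E)$ be the least number $L\ge1$ such that
\begin{equation}\label{defL}
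\|\Pi_\lambda v\|_{L^2(E)}\le(\lambda L/\tau)^{1/p}\|v\|_2\qquad\text{for all $v$ and all }\lambda\le\tau .
\end{equation}
We always have $L(E)\le\tau$. The exponent $\gamma$ comes from the next lemma.

\begin{lemma}\label{Lem::cover}
Suppose that $E$ is covered by $K\ge1$ balls of radius $T/\tau$, where $T\ge1$. Then
\[
L(E)\lesssim\min\big\{K^{1/2}T,\ (K^{1/d}T)^p\big\},\qquad L(E)^{1/p'}\lesssim(KT^\gamma)^{1/d}.
\]
\end{lemma}

\begin{proof}
Let $\theta\le1$ be the norm of $\Pi_\lambda:L^2(\Cy)\to L^2(E)$. The second estimate of Lemma \ref{Lem::proj} gives $\theta^p\le\theta\lesssim K^{1/2}T\lambda/\tau$. The first one, with H\"older's inequality, gives
\[
\theta\lesssim|E|^{1/d}\lambda^{1/p}\tau^{1/p'}\lesssim K^{1/d}T(\lambda/\tau)^{1/p}.
\]
This proves the first claim. Since $d/p'=(d-2)/2$, it follows that
\[
L(E)^{d/p'}\lesssim K\min\Big\{K^{\frac{d-6}4}T^{\frac{d-2}2},\ K^{-\frac4{d+2}}T^{\frac{d(d-2)}{d+2}}\Big\}.
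\]
If $d\le6$, the first entry is at most $T^{(d-2)/2}$. If $d>6$, the first entry is at most $T^{d-4}$ for $K\le T^2$, and the second is at most $T^{d-4}$ for $K\ge T^2$.
\end{proof}

\section{Carleman inequalities}

We begin with power weights. The reduction to \eqref{sogge} follows Jerison \cite{Jer86}, and the term $\dv F$ is measured in both $L^p$ and $L^2$ as in \cite{CET24}.

\begin{prop}\label{Prop::power}
Let $\tau\in\T$ and $u\in W^{1,2}(\R^d;\C^m)$. Suppose that
\[
\Delta u=f+\dv F+\sum_i(h_i+\dv H_i),
\]
where the sum is finite, all functions have compact support in $\R^d\setminus\{0\}$, and $h_i,H_i$ vanish outside a set $E_i$. Put
\[
\Nc=\Big\||x|^{-\tau}\Big(|f|+\frac{\tau|F|}{|x|}\Big)\Big\|_p+\big\||x|^{-\tau}F\big\|_2
+\sum_iL(E_i)^{1/p}\Big\||x|^{-\tau}\Big(\frac{|x||h_i|}\tau+|H_i|\Big)\Big\|_2 .
\]
Then for every measurable set $E$,
\[
\big\||x|^{-\tau}u\big\|_{p'}+L(E)^{-1/p'}\big\||x|^{-\tau}[u]_\tau\big\|_{L^2(E)}\lesssim\Nc .
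\]
All norms here are taken with respect to $dx$.
\end{prop}

\begin{proof}
Norms of $v$ and $\psi$ below are taken on $\Cy$, where $dt\,d\omega=|x|^{-d}dx$. Let $v=|x|^{\frac{d-2}2-\tau}u$. It suffices to show that $\|v\|_{p'}\lesssim\Nc$ and $\|Zv\|_{L^2(E)}\lesssim L(E)^{1/p'}\Nc$. We have
\[
|x|^{\frac{d+2}2-\tau}\Delta u=Pv,\qquad P=(\partial_t-\tau-\Lambda)(\partial_t-\tau+\Lambda).
\]
The modulus of the symbol of $P$ is comparable to $\lambda\tau$ on the range of $\Pi_\lambda$, and to $(|D_t|+\Lambda+\tau)^2$ on the range of $\Pi_\infty$.

For $\psi\in W^{1,2}(\Cy)$ put $\tilde\psi=|x|^{-\tau-\frac{d-2}2}\psi$. The pairing $\langle Pv,\psi\rangle$ on $\Cy$ equals the pairing $\langle\Delta u,\tilde\psi\rangle$ on $\R^d$, and $[\tilde\psi]_\tau\lesssim|x|^{-\tau-d/2}|Z\psi|$. By H\"older's inequality,
\[
|\langle Pv,\psi\rangle|\lesssim\Nc\Big(\|\psi\|_{p'}+\min\big\{\tau^{-1}\|Z\psi\|_{p'},\|Z\psi\|_2\big\}+\max_iL(E_i)^{-1/p}\|Z\psi\|_{L^2(E_i)}\Big).
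\]
By the Sobolev inequality the bracket is always $\lesssim\|Z\psi\|_2$. Therefore
\[
\|\Pi_\infty v\|_{p'}\lesssim\|Z\Pi_\infty v\|_2\lesssim\Nc .
\]
If $\psi=\Pi_\lambda\psi$, the bracket is $\lesssim\lambda^{1/p}\tau^{1/p'}\|\psi\|_2$, by Lemma \ref{Lem::proj} and \eqref{defL}. Hence $\|\Pi_\lambda v\|_2\lesssim\lambda^{-1/p'}\tau^{-1/p}\Nc$. Using Lemma \ref{Lem::proj} and \eqref{defL} once more,
\[
\|\Pi_\lambda v\|_{p'}\lesssim(\lambda/\tau)^{2/d}\Nc,\qquad
\|Z\Pi_\lambda v\|_{L^2(E)}\lesssim\min\big\{1,(\lambda L(E)/\tau)^{1/p}\big\}(\tau/\lambda)^{1/p'}\Nc .
\]
Since $1/p>1/p'$, the sums over dyadic $\lambda\le\tau$ are $\lesssim\Nc$ and $\lesssim L(E)^{1/p'}\Nc$ respectively.
\end{proof}

Next we convexify and tilt the weight. Let $D=\{e^{-3}\le|x|\le e^3\}$, and let $x^*=x/|x|^2$ be the inversion, which is a bi-Lipschitz map of $D$ onto itself. Define
\[
\varphi_\xi(x)=-\tau\log|x|+\kappa|x^*|^2+\xi\cdot x^* .
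\]
For the rest of this section we assume that
\begin{equation}\label{param}
\tau\in\T,\qquad1\le\kappa\le c_0\tau,\qquad|\xi|\le\kappa,\qquad|g-I|+|\nabla g|\le c_0\kappa/\tau\ \text{ on }D .
\end{equation}
The small constant $c_0=c_0(d,m)$ is fixed in the next two proofs, and the implicit constants there do not depend on it. We osculate $\varphi_\xi$ by moving the pole of the power weight.

\begin{lemma}\label{Lem::osc}
Let $b\in D$ and $S=g(b)^{-1/2}$. There are $a\in\R^d$ with $|a|\lesssim c_0$ and $C_b\in\R$ such that $\varphi^b(x)=C_b-\tau\log|S(x-a)|$ satisfies
\[
\varphi_\xi(x)-\varphi^b(x)\approx\kappa|x-b|^2,\qquad x\in D .
\]
\end{lemma}

\begin{proof}
Write $X=x^*$ and $B=b^*$, and let $a$ range over the ball $|a|\le(2e^3+2)\kappa/\tau$. Since $|x-a|^2/|x|^2=1-2a\cdot X+|a|^2|X|^2$, we have
\[
\log\frac{|S(x-a)|}{|x|}=-a\cdot X+R_a(X),\qquad\|R_a\|_{C^2(D)}\lesssim|a|^2+|S-I|\lesssim c_0\kappa/\tau .
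\]
For small $c_0$, the continuous map $a\mapsto(2\kappa B+\xi)/\tau+\nabla R_a(B)$ sends this ball into itself. Let $a$ be a fixed point. Then
\[
\varphi_\xi+\tau\log|S(x-a)|=C_b+\kappa|X-B|^2+\tau\big(R_a(X)-R_a(B)-\nabla R_a(B)\cdot(X-B)\big)
\]
for a constant $C_b$. The last term is $O(c_0\kappa|X-B|^2)$, and $|X-B|\approx|x-b|$.
\end{proof}

\begin{prop}\label{Prop::Car}
Let $u\in W^{1,2}(\R^d;\C^m)$ satisfy $\dv(g\nabla u)=f+\dv F+h+\dv H$, where $u,f,F,h,H$ are supported in $D$. Write $\varphi=\varphi_\xi$ and
\[
\Nc=\|e^\varphi(|f|+\tau|F|)\|_p+\|e^\varphi F\|_2+\tau^{1/p}\|e^\varphi(\tau^{-1}|h|+|H|)\|_2 .
\]
Then
\begin{equation}\label{Car1}
\|e^\varphi u\|_{p'}+\tau^{-1/p'}\|e^\varphi[u]_\tau\|_2\lesssim\Nc .
\end{equation}
Moreover, if $E\subset D$ is covered by $K$ balls of radius $1/\kappa$, then
\begin{equation}\label{Car2}
\|e^\varphi[u]_\tau\|_{L^2(E)}\lesssim\big(K(\tau/\kappa)^\gamma\big)^{1/d}\Nc .
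\end{equation}
\end{prop}

\begin{proof}
Let $\ell=\kappa^{-1/2}$, so that $1\le\tau\ell\le\tau$. For $\nu\in\Z^d$ put $Q_\nu=D\cap\ell(\nu+[0,1)^d)$. Define $\Nc_\nu$ like $\Nc$ with the norms taken over $Q_\nu$, and let
\[
X_\nu=(\tau\ell)^{-1/p'}\|e^\varphi[u]_\tau\|_{L^2(Q_\nu)} .
\]
As $p<2$, we have $\|(\Nc_\nu)\|_{\ell^2}\lesssim\Nc$.

Fix a nonempty $Q_\nu$ and $b\in Q_\nu$, and take $S,a,\varphi^b$ from Lemma \ref{Lem::osc}. Then $e^{\varphi^b}\approx e^\varphi$ on $Q_\nu$, and $e^{\varphi^b}\lesssim e^{-c|\nu-\nu'|^2}e^\varphi$ on $Q_{\nu'}$. Write the equation as
\[
\dv(g(b)\nabla u)=f+\dv F+h+\dv\big(H+(g(b)-g)\nabla u\big).
\]
In the variable $\tilde x=S(x-a)$ the left side is $\Delta u$, and $e^{\varphi^b}$ is a constant multiple of $|\tilde x|^{-\tau}$. On $D$ we have $|\tilde x|\approx1$, so Euclidean and cylindrical distances are comparable. In this variable Lemma \ref{Lem::cover} gives
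\[
L(Q_{\nu'})\lesssim\tau\ell,\qquad L(E\cap Q_\nu)^{1/p'}\lesssim\Gamma:=\big(K(\tau/\kappa)^\gamma\big)^{1/d}.
\]
On $Q_{\nu'}$ we have $|g(b)-g|\lesssim c_0\kappa\tau^{-1}\ell(1+|\nu-\nu'|)$. Since $\kappa\ell^2=1$,
\[
(\tau\ell)^{1/p}\|e^\varphi(g(b)-g)\nabla u\|_{L^2(Q_{\nu'})}\lesssim c_0(1+|\nu-\nu'|)X_{\nu'} .
\]
We apply Proposition \ref{Prop::power}, with the sets $Q_{\nu'}$ as the $E_i$, and obtain
\[
X_\nu+\|e^\varphi u\|_{L^{p'}(Q_\nu)}+\Gamma^{-1}\|e^\varphi[u]_\tau\|_{L^2(E\cap Q_\nu)}
\lesssim\sum_{\nu'}e^{-c|\nu-\nu'|^2}\big(\Nc_{\nu'}+c_0(1+|\nu-\nu'|)X_{\nu'}\big).
\]
The $\ell^2$ norm in $\nu$ of the right side is $\lesssim\Nc+c_0\|(X_\nu)\|_{\ell^2}$, and the second term is absorbed if $c_0$ is small. Both inequalities follow, since $p'>2$ and $\ell\le1$.
\end{proof}

\section{Growth of the order of vanishing}

For a measure $\mu$ on $\R^d$ we write $d\mu_\xi=e^{\xi\cdot x}d\mu$, and $\|\mu\|$ for the total mass. We use the following case of Wolff's lemma \cite[Lemma 1]{Wol92}. If $\mu\neq0$ is a finite positive measure with compact support, then there are vectors $\xi_i$ with $|\xi_i|\le1$ and pairwise disjoint convex sets $C_i$ such that
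\begin{equation}\label{wolff}
\mu_{\xi_i}(C_i)\ge\tfrac12\|\mu_{\xi_i}\|,\qquad\sum_i|C_i|^{-1}\gtrsim1 .
\end{equation}
A convolution turns volumes into covering numbers.

\begin{lemma}\label{Lem::measure}
Let $\mu$ be as above and $\kappa>0$. There are vectors $\xi_i$ with $|\xi_i|\le\kappa$ and Borel sets $E_i\subset\supp\mu$, with $E_i$ covered by $K_i$ balls of radius $1/\kappa$, such that
\[
\mu_{\xi_i}(E_i)\ge\tfrac14\|\mu_{\xi_i}\|,\qquad\sum_i1_{E_i}\lesssim1,\qquad\sum_iK_i^{-1}\gtrsim1 .
\]
\end{lemma}

\begin{proof}
By scaling we may take $\kappa=1$. Let $\beta$ be Lebesgue measure on the unit ball. Apply \eqref{wolff} to $\mu*\beta$, and set
\[
E_i=\big\{x\in\supp\mu:\ \beta_{\xi_i}(C_i-x)\ge\tfrac14\|\beta_{\xi_i}\|\big\}.
\]
Since $(\mu*\beta)_\xi=\mu_\xi*\beta_\xi$,
\[
\tfrac12\|\mu_{\xi_i}\|\|\beta_{\xi_i}\|\le\int\beta_{\xi_i}(C_i-x)\,d\mu_{\xi_i}(x)\le\big(\mu_{\xi_i}(E_i)+\tfrac14\|\mu_{\xi_i}\|\big)\|\beta_{\xi_i}\|,
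\]
which is the first claim. For $x\in E_i$ we have $|C_i\cap B(x,1)|\gtrsim1$. The $C_i$ are disjoint, so $x$ lies in boundedly many $E_i$. The same bound shows that a maximal $1$-separated subset of $E_i$ has $K_i\lesssim|C_i|$ points.
\end{proof}

Now let $u$ solve \eqref{eq} near the annuli under consideration. Put
\begin{gather*}
M_j(\tau)=\big\||x|^{-\tau}u\big\|_{L^{p'}(A_j)}+\tau^{-1/p'}\big\||x|^{-\tau}[u]_\tau\big\|_{L^2(A_j)},\\
\delta_j=\big\||g-I|+|x||\nabla g|\big\|_{L^\infty(A_j)},\qquad
\epsilon_j=\max_{|i-j|\le R}\big(\delta_i+w_i^{q_d}\big).
\end{gather*}
We call $j$ \emph{good} if $\epsilon_j\le c_1$ and $\|V\|_{L^{d/2}(A_i)}\le c_1$ for $|i-j|\le R$. The integer $R\ge3$ and the constant $c_1<1$ depend only on $d$ and $m$, and are chosen in the next two lemmas. A dilation by an integer power of $e$ shifts the indices, and multiplies all the $M_j(\tau)$ by a common factor. For a cutoff function $\chi$ we shall use the identity
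\begin{equation}\label{cut}
\dv(g\nabla(\chi u))=(\chi f-\nabla\chi\cdot F)+\dv(\chi F)+h+\dv H,\qquad h=g\nabla\chi\cdot\nabla u,\quad H=u\,g\nabla\chi .
\end{equation}

The first lemma bounds from below the cost of raising the order by one.

\begin{lemma}\label{Lem::one}
Let $j$ be good and $\tau\in\T$. If $M_j(\tau)>0$ and $M_i(\tau)\le M_j(\tau)$ for $|i-j|\le R$, then $\epsilon_j\gtrsim1/\tau$.
\end{lemma}

\begin{proof}
Choose $0\le\chi\le1$ equal to $1$ on $A_j$ and supported in $\bigcup_{|i-j|\le R}A_i$, with $|x||\nabla\chi|\le2/R$. Then $\Delta(\chi u)$ is the right side of \eqref{cut} plus $\dv((I-g)\nabla(\chi u))$. We have
\[
\tau^{-1}|x||h|+|H|\lesssim(R\tau)^{-1}[u]_\tau,\qquad|(I-g)\nabla(\chi u)|\lesssim\epsilon_j[u]_\tau .
\]
Apply Proposition \ref{Prop::power} with the trivial bound $L\le\tau$ for all sets, and estimate the terms with $f$ and $F$ by H\"older's inequality. With $M=M_j(\tau)$ and $C$ independent of $R$, this gives
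\[
M\le CR^{-1/2}M+CR\big(c_1+\epsilon_j^{1/q_d}\tau^{1/p'}+\epsilon_j\tau\big)M .
\]
Fix $R$ with $CR^{-1/2}\le\frac14$, and require $CRc_1\le\frac14$. Since $q_d\le p'$ and $\epsilon_j\le1$, we get $(\epsilon_j\tau)^{1/p'}+\epsilon_j\tau\gtrsim1$.
\end{proof}

The second lemma does the same for a large increment.

\begin{lemma}\label{Lem::many}
There is $n_0=n_0(d,m)\ge1$ with the following property. Let $j$ be good, $\tau\in\T$ and $n_0\le n\le\tau$. If $M_j(\tau)>0$ and $M_{j\pm2}(\tau)\le e^{-n}M_j(\tau)$, then $\epsilon_j\gtrsim n/\tau$.
\end{lemma}

\begin{proof}
We may take $j=0$. Let $\kappa=n\min\{c_0,e^{-6}/8\}$. For large $n_0$ we have $1\le\kappa\le c_0\tau$, and
\begin{equation}\label{n4}
\big|\varphi_\xi+\tau\log|x|\big|\le n/4\quad\text{on }D,\qquad|\xi|\le\kappa .
\end{equation}
If $\epsilon_0\ge e^{-3}c_0\kappa/\tau$ we are done, so we may assume that \eqref{param} holds.

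Fix $0\le\chi\le1$ equal to $1$ on $A_{-1}\cup A_0\cup A_1$ and supported in $\bigcup_{|i|\le2}A_i$. Let $\tilde u=\chi u$. Apply Proposition \ref{Prop::Car} to \eqref{cut}, and denote the two sides of \eqref{Car1} by $\Xc_\xi$ and $\Nc_\xi$. By \eqref{n4}, $\Xc_\xi\ge e^{-n/4}M_0(\tau)>0$. We have
\[
|\chi f-\nabla\chi\cdot F|\le V|\tilde u|+W|\nabla\tilde u|+2W|\nabla\chi||u|,\qquad|\chi F|\le W|\tilde u| .
\]
The terms containing $\nabla\chi$, including $h$ and $H$, live on $A_{\pm2}$. Their contribution to $\Nc_\xi$ is
\[
\lesssim e^{n/4}\big(M_{-2}(\tau)+M_2(\tau)\big)\lesssim e^{-n/2}\Xc_\xi .
\]
H\"older's inequality bounds $\|e^{\varphi_\xi}V\tilde u\|_p+\|e^{\varphi_\xi}W\tilde u\|_2$ by a multiple of $c_1^{1/q_d}\Xc_\xi$. Since $\Xc_\xi\lesssim\Nc_\xi$, all these terms are absorbed if $c_1$ is small and $n_0$ is large. What remains is
\begin{equation}\label{absorbed}
0<\Nc_\xi\lesssim\big\|e^{\varphi_\xi}W[\tilde u]_\tau\big\|_p\qquad\text{for all }|\xi|\le\kappa .
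\end{equation}

Let $\mu$ be the image of $(e^{\varphi_0}W[\tilde u]_\tau)^pdx$ under the inversion. Then $\mu_{p\xi}$ is the image of $(e^{\varphi_\xi}W[\tilde u]_\tau)^pdx$. Apply Lemma \ref{Lem::measure} to $\mu$, divide the resulting vectors by $p$, and invert the resulting sets. We obtain $|\xi_i|\le\kappa$ and sets $E_i\subset D$ of bounded overlap, with $E_i$ covered by $O(K_i)$ balls of radius $1/\kappa$ and $\sum K_i^{-1}\gtrsim1$. The set $E_i$ carries at least a quarter of the integral of $(e^{\varphi_{\xi_i}}W[\tilde u]_\tau)^p$. By \eqref{absorbed}, H\"older's inequality and \eqref{Car2},
\[
\Nc_{\xi_i}\lesssim\|W\|_{L^d(E_i)}\big\|e^{\varphi_{\xi_i}}[\tilde u]_\tau\big\|_{L^2(E_i)}
\lesssim\|W\|_{L^d(E_i)}\big(K_i(\tau/\kappa)^\gamma\big)^{1/d}\Nc_{\xi_i}.
\]
Thus $\int_{E_i}W^d\gtrsim K_i^{-1}(\kappa/\tau)^\gamma$. Summing over $i$ gives $\int_DW^d\gtrsim(\kappa/\tau)^\gamma$. On the other hand $\int_DW^d\lesssim\epsilon_0^{d/q_d}=\epsilon_0^\gamma$.
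\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm::main} (i)]
The condition $\sum w_j^{q_d}<\infty$ makes the left side of \eqref{weak} vanish, so we assume \eqref{weak}. After a linear change of variables, $g(0)=I$ and $\overline{B(0,1)}\subset\Omega$. Each new annulus meets boundedly many old ones and conversely, so the left side of \eqref{weak} changes at most by a factor depending on $d$ and $g(0)$. Now $\delta_j=O(e^{-j})$ and $w_j\to0$. Hence $\epsilon_j\to0$, and all large $j$ are good.

\smallskip\noindent
\emph{Step 1: $u$ vanishes near $0$.} Suppose not. Test \eqref{eq} with $\chi^2\overline u$, where $\chi$ is a cutoff adapted to $A_j$, and absorb the potentials by the Sobolev inequality. For large $j$ this gives
\[
\|u\|_{L^{p'}(A_j)}+\|\nabla u\|_{L^2(A_j)}\lesssim e^j\|u\|_{L^2(A_{j-1}\cup A_j\cup A_{j+1})}.
\]
As $u$ is flat, $M_j(\tau)\to0$ as $j\to\infty$ for each $\tau$. So every $\tau\in\T$ lies in one of the sets
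\[
I_j=\Big\{\tau\in\T:\ M_j(\tau)=\max_{i\ge0}M_i(\tau)\Big\},\qquad j\ge0,
\]
and the maximum is positive. Each $I_j$ is finite. Indeed, $u\not\equiv0$ on some $A_i$ with $i\ge j+2$, and then $M_i(\tau)$ grows at least like $e^{i\tau}$, while $M_j(\tau)=O(\tau e^{(j+1)\tau})$.

Let $j$ be large with $I_j\ne\emptyset$, and put $\tau_j=\min I_j$. We claim that
\begin{equation}\label{count}
\#I_j\lesssim\epsilon_j\tau_j .
\end{equation}
For $2\le\tau\le\tau'$, the definition of $M_i$ gives
\[
(\tau/\tau')^{1/p'}e^{i(\tau'-\tau)}M_i(\tau)\le M_i(\tau')\le(\tau'/\tau)^{1/p}e^{(i+1)(\tau'-\tau)}M_i(\tau).
\]
Since $\tau'/\tau\le e^{(\tau'-\tau)/2}$, it follows that
\begin{equation}\label{ratio}
M_{i+2}(\tau)M_i(\tau')\le e^{-(\tau'-\tau)/2}M_{i+2}(\tau')M_i(\tau).
\end{equation}
Suppose that $n$ is an integer with $n_0\le n\le\tau_j$ and $\#I_j>4n$. Then $I_j$ contains some $\tau'\ge\tau_j+4n$. Let $\tau=\tau_j+2n\le3\tau_j$. Apply \eqref{ratio} with $i=j$ to the pair $\tau\le\tau'$, and with $i=j-2$ to the pair $\tau_j\le\tau$. This gives $M_{j\pm2}(\tau)\le e^{-n}M_j(\tau)$, so $n\le C_1\epsilon_j\tau_j$ by Lemma \ref{Lem::many}. By Lemma \ref{Lem::one} we may choose $C_1$ so that $1\le C_1\epsilon_j\tau_j$ holds in any case. The integer $n=\lceil2n_0C_1\epsilon_j\tau_j\rceil$ exceeds $C_1\epsilon_j\tau_j$, and it lies in $[n_0,\tau_j]$ because $\epsilon_j$ is small. For this $n$ we must therefore have $\#I_j\le4n$, which proves \eqref{count}.

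If $I_j$ meets $[2,N]$, then $\epsilon_j\ge c/N$ by \eqref{count}. Hence, as $N\to\infty$,
\[
\log N\le\sum_{\tau\in\T,\ \tau\le N}\frac1\tau+O(1)
\lesssim\sum_{j:\ \epsilon_j\ge c/N}\epsilon_j+O(1)
\lesssim\sum_{i:\ w_i^{q_d}\ge c/(2N)}w_i^{q_d}+O(1),
\]
where the last step uses $\sum\delta_i<\infty$. By \eqref{weak}, $\#\{i:w_i^{q_d}>s\}\le c_*/s$ for small $s$. Integrating in $s$, we see that the last sum is at most $c_*\log N+O(1)$. This is a contradiction if $c_*$ is small.

\smallskip\noindent
\emph{Step 2: $u\equiv0$.} Otherwise, by Step 1 and connectedness, $\supp u$ has a boundary point $x_1\in\Omega\setminus\{0\}$. Take $x_2\notin\supp u$ close to $x_1$. Choose affine coordinates centered at $x_2$, and normalize the equation, so that $g(0)=I$ and $\dist(0,\supp u)=\frac12$. The annuli $A_i$ with $|i|\le R$ shrink to $x_1$ as $x_2\to x_1$. So we may assume that the index $0$ is good and that $\epsilon_0$ is as small as we wish. Now $M_2(\tau)=0$, $M_{-2}(\tau)=O(\tau e^{-\tau})$, and $M_0(\tau)\ge\|u\|_{L^{p'}(A_0)}>0$. For large $\tau$, Lemma \ref{Lem::many} applies with $n=\tau/2$ and gives $\epsilon_0\gtrsim1$, a contradiction.
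\end{proof}

\section{Construction of a flat solution}

Apart from the symbols fixed in the introduction, the notation of this section is independent of the previous ones. Write $x=(z,y)\in\C\times\R^{d-2}$ and
\[
r=|x|=e^{-t},\qquad z=\rho e^{i\theta},\qquad s=|y|,\qquad\eta=y/r,\qquad\zeta=s+i\rho=re^{i\beta}.
\]
Thus $0\le\beta\le\frac\pi2$ and $|\eta|=\cos\beta$. We always take $t$ large, and $o(1)$ refers to $t\to\infty$. Let $b=2$ if $d\le6$, and $b=4$ if $d\ge7$. Define the following functions of $t$:
\[
\tau=bt^{b-1},\quad\kappa=t^{b-2},\quad k=t^{(3b-4)/4},\quad K=k\log^2t,\quad\delta=K/\tau,\quad h=r/\tau .
\]
They satisfy
\begin{equation}\label{rel}
\tau\sqrt\kappa=bk^2,\qquad1\le\kappa\le k,\qquad\delta\approx t^{-b/4}\log^2t,\qquad\kappa^{d/2}k^{2-d}=t^{-\gamma}.
\end{equation}

We first show that it is enough to construct an approximate solution, without regard to its critical points. A positive Borel function $\Ec$ on a punctured ball is \emph{tempered} if $\Ec(x')\approx\Ec(x)$ for $|x'-x|\le h(x)$. A \emph{blow-up} of $v$ relative to $\Ec$ is a locally uniform limit on $\R^d$ of functions
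\begin{equation}\label{resc}
\xi\mapsto v\big(x_n+h(x_n)\xi\big)/\Ec(x_n),\qquad x_n\to0 .
\end{equation}

\begin{lemma}\label{Lem::correct}
Let $v$ be real, smooth near $0$ and flat at $0$. Let $\Ec$ and $\varepsilon$ be tempered, with $\varepsilon=o(1)$ and $\Ec=O(r^N)$ for all $N$. Assume that
\[
|v|\lesssim\Ec,\qquad h^2|\Delta v|\lesssim\varepsilon\Ec,
\]
and that no blow-up of $v$ relative to $\Ec$ is constant. Then on a smaller ball there is a real smooth function $u\not\equiv0$, flat at $0$, with $|\Delta u|\le C\varepsilon h^{-1}|\nabla u|$.
\end{lemma}

\begin{proof}
By interior estimates, the functions \eqref{resc} are bounded in $C^{1,1/2}$ on every fixed ball. So every such sequence has a subsequence converging in $C^1_\loc$ to a nonconstant harmonic function, whose critical set has measure zero. Fix $\mu\in(0,1)$. By compactness there is $c_\mu>0$ such that, for all small $x$, the set
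\[
G=\{h|\nabla v|\ge c_\mu\Ec\}
\]
fills all but a fraction $\mu$ of $B_x=B(x,h(x))$. By regularizing at the scale $r^2$, choose a smooth $Q$ on the punctured ball such that $0\le Q\le\mu^{-1}h^{-2}$, $Q=\mu^{-1}h^{-2}$ on $G$, $Q(x)=0$ if $\dist(x,G)\ge r^2$, and each derivative of $Q$ is bounded by a power of $1/r$. Since $r^2=o(h)$, the $C^{1,1/2}$ bound gives $h|\nabla v|\gtrsim c_\mu\Ec$ on $\supp Q$ near $0$.

Fix a small $r_0$. For $0<r_1<r_0$, solve $\Delta w-Qw=-\Delta v$ in $\{r_1<r<r_0\}$ with zero boundary values, and extend $w$ by zero. By Kato's inequality, $\Delta|w|\ge Q|w|-|\Delta v|$. Let $B'_x=B(x,h(x)/2)$. The sub-mean value inequality, and testing against a cutoff in $B_x$, give respectively
\[
|w(x)|\lesssim\frac1{|B'_x|}\int_{B'_x}|w|+\varepsilon\Ec(x),\qquad
\frac1{|B'_x|}\int_{B'_x}h^2Q|w|\lesssim\sup_{B_x}|w|+\varepsilon\Ec(x).
\]
Splitting $B'_x$ into $G$ and its complement, we get $|w(x)|\lesssim\mu\sup_{B_x}|w|+\varepsilon\Ec(x)$, with a constant independent of $\mu$ and $r_1$. Divide by the tempered function $\varepsilon\Ec$ and take the supremum. If $\mu$ was chosen small, this yields $|w|\lesssim\varepsilon\Ec$. Letting $r_1\to0$ along a sequence, we obtain a solution $w$ on $\{0<r<r_0\}$ with the same bound.

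By interior estimates, $h|\nabla w|\le C\varepsilon\Ec$, and every derivative of $w$ is $O(r^N)$ for all $N$. Thus $u=v+w$ is smooth and flat at $0$, and $\Delta u=Qw$. Outside $\supp Q$ the function $u$ is harmonic. On $\supp Q$, near $0$, we have $h|\nabla u|\ge c\Ec>0$ and $h^2|\Delta u|\le C\varepsilon\Ec$.
\end{proof}

We now construct $v$ away from the plane $y=0$. On the right half-plane let $\Phi(\zeta)=\exp(-(\log\zeta)^b)$. All derivatives of $\Phi$ vanish to infinite order at $0$. We have $|\Phi(\zeta)|=e^{-\psi(t,\beta)}$ with $\psi=\RE(t-i\beta)^b$, and
\begin{equation}\label{psi}
\zeta\Phi'(\zeta)/\Phi(\zeta)=\tau(1+o(1)),\qquad\partial_t\psi=\tau+O(\sqrt\kappa),\qquad\partial_\beta\psi=O(\kappa).
\end{equation}
The function
\[
H(s,z)=\frac12\int_0^{2\pi}\Phi\big(s+i\RE(ze^{-i\omega})\big)\,d\omega=\int_0^\pi\Phi(s+i\rho\cos\omega)\,d\omega
\]
is real and harmonic in the half-space $\{s>0\}$ of $\R\times\C$. It obeys an analogue of Laplace's asymptotic formula for the Legendre polynomials. Below, $J_0$ is the Bessel function.

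\begin{lemma}\label{Lem::H}
Let $t\to\infty$ with $0\le\beta<\frac\pi2$. If $\tau\beta$ stays bounded, then $H=|\Phi(\zeta)|\big(\pi J_0(\tau\beta)+o(1)\big)$. If $\tau\beta\to\infty$, then
\[
H=\Big(\frac{2\pi}{\tau\sin\beta}\Big)^{1/2}\Big(\RE\big[e^{i(\beta/2-\pi/4)}\Phi(\zeta)\big]+o(|\Phi(\zeta)|)\Big).
\]
\end{lemma}

\begin{proof}
In the first case \eqref{psi} gives $\Phi(s+i\rho\cos\omega)=\Phi(s)(e^{i\tau\beta\cos\omega}+o(1))$ uniformly in $\omega$, and the claim follows. In the second case, substitute $w=s+i\rho\cos\omega$ and move the path to the two radii joining $\overline\zeta$ and $\zeta$ to $0$. Then put $w=\zeta e^{-\lambda/\tau}$. This gives
\[
H=\frac1i\int_{\overline\zeta}^\zeta\frac{\Phi(w)\,dw}{\sqrt{(\zeta-w)(\overline\zeta-w)}}
=2\IM\bigg[\frac{e^{i\beta}}\tau\int_0^\infty\frac{\Phi(\zeta e^{-\lambda/\tau})\,e^{-\lambda/\tau}\,d\lambda}{\sqrt{(1-e^{-\lambda/\tau})(1-e^{2i\beta-\lambda/\tau})}}\bigg],
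\]
with the principal root. By \eqref{psi}, the quotient $\Phi(\zeta e^{-\lambda/\tau})/\Phi(\zeta)$ tends to $e^{-\lambda}$ and has modulus at most $e^{-\lambda/2}$. The quantity $\tau(1-e^{-\lambda/\tau})$ tends to $\lambda$ and is at least $\lambda e^{-\lambda/\tau}$. Finally $1-e^{2i\beta-\lambda/\tau}=2e^{i(\beta-\pi/2)}\sin\beta\,(1+o(1))$, and its modulus is at least $\sin\beta$. We conclude by dominated convergence, using $\int_0^\infty e^{-\lambda}\lambda^{-1/2}d\lambda=\sqrt\pi$.
\end{proof}

Let $\nu=\frac{d-3}2$, and in the region $k|\eta|\ge\frac12$ define
\[
v_\out=s^{-\nu}H(s,z),\qquad\Ec_\out=s^{-\nu}e^{-\psi(t,\beta)}(1+\tau\beta)^{-1/2}.
\]
Here $h=o(s)$, so $\Ec_\out$ is tempered. On functions of $(s,z)$ we have $\Delta=\partial_s^2+2\nu s^{-1}\partial_s+\Delta_z$. Therefore $\Delta v_\out=\nu(1-\nu)s^{-2}v_\out$. With Lemma \ref{Lem::H} and interior estimates we get, for $k|\eta|\ge1$,
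\begin{equation}\label{outer}
|v_\out|+h|\nabla v_\out|\lesssim\Ec_\out,\qquad r^2|\Delta v_\out|\lesssim|\eta|^{-2}\Ec_\out .
\end{equation}
Lemma \ref{Lem::H} also identifies the blow-ups of $v_\out$ relative to $\Ec_\out$ in this region. Let $\xi_1$ be the rescaled variable $t$. Each blow-up is a nonzero multiple of $e^{-\xi_1}$ times either a cosine of the rescaled variable $\beta$ or the function $J_0$ of the rescaled variable $\rho$. None of them is constant.

Near the plane $y=0$ we use waves which oscillate in $\theta$. The passage from one angular frequency to the next is in the spirit of \cite{AB94,Wol94}. We work in the region $k|\eta|\le3\log t$, with the coordinates $(t,\theta,\eta)$, in which
\begin{equation}\label{lap}
r^2\Delta=\partial_t^2-(d-2)\partial_t+\frac{\partial_\theta^2}{1-|\eta|^2}+\Delta_\eta-\sum_{i,j}\eta_i\eta_j\partial_{\eta_i}\partial_{\eta_j}-(d-1)\eta\cdot\nabla_\eta .
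\end{equation}
Fix $0\le a\in C_c^\infty(-1,1)$ with $\sum_{l\in\Z}a(\cdot-l)=1$. For large integers $l$ put $t_l=l^{2/b}$ and
\[
a_l(t)=a(t^{b/2}-l),\quad K_l=K(t_l),\quad n_l=\big\lfloor(\tau(t_l)^2-K_l^2)^{1/2}\big\rfloor,\quad\Theta_l=n_l\theta+(-1)^lK_l\eta_1 .
\]
On $[t_{l-1},t_{l+1}]$, which contains $\supp a_l$, we have $|t-t_l|\lesssim\kappa^{-1/2}$. Hence on this interval
\begin{equation}\label{modes}
n_l^2+K_l^2=\tau^2+O(k^2),\qquad n_{l+1}-n_l=O(\sqrt\kappa),\qquad K_l=K(1+O(\delta)).
\end{equation}
Define
\[
E=r^{-\nu}t^{d+7}\exp\big(-\psi(t,\tfrac\pi2)-k^2|\eta|^2\big),\qquad A=\sum_la_le^{i\Theta_l},\qquad\Ec_\inn=E\,(|A|+\delta).
\]
The function $EA$ is almost harmonic, but its Laplacian is too large near the zeros of $A$. The next lemma repairs this without moving the zeros.

\begin{lemma}\label{Lem::inner}
In the region $k|\eta|\le3\log t$ there is a smooth function $U$, all of whose derivatives are $O(r^N)$ for every $N$, such that
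\[
U=EA\,(1+o(1)),\qquad h|\nabla U|\lesssim E,\qquad r^2|\Delta U|\lesssim K^2\Ec_\inn .
\]
The function $\Ec_\inn$ is tempered, and every blow-up of $\RE U$ relative to $\Ec_\inn$, along points with $k|\eta|\le2\log t$, depends nontrivially on the rescaled variable $\theta$.
\end{lemma}

\begin{proof}
Call a family $\sigma_l(t,\eta)$ a \emph{symbol} if $\sigma_l$ vanishes for $t\notin\supp a_l$, and $|\partial_t^i\nabla_\eta^j\sigma_l|\le C_{ij}\kappa^{i/2}k^j$ in our region, uniformly in $l$. For example, $a_l$ is a symbol. We claim that for every symbol $\sigma_l$ there is a symbol $\tilde\sigma_l$ with
\begin{equation}\label{symbol}
r^2\Delta\big(E\sigma_le^{i\Theta_l}\big)=\frac{K^2}{\log t}\,E\tilde\sigma_le^{i\Theta_l}.
\end{equation}
Indeed, conjugation by $Ee^{i\Theta_l}$ replaces $\partial_t$, $\partial_\theta$ and $\nabla_\eta$ by
\[
\partial_t-\tau+O(\sqrt\kappa),\qquad\partial_\theta+in_l,\qquad\nabla_\eta-2k^2\eta+i(-1)^lK_le_1 .
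\]
The leading terms in \eqref{lap} add up to $(\tau^2-n_l^2-K_l^2)\sigma_l$, which is $O(k^2)$ by \eqref{modes}. By \eqref{rel}, the other terms are
\[
O\big(\tau\sqrt\kappa+\tau^2|\eta|^2+Kk\log t\big)=O(k^2\log^3t)=O(K^2/\log t).
\]
Each derivative of these terms costs at most a factor $C\sqrt\kappa$ in $t$ and $Ck$ in $\eta$. This proves \eqref{symbol}.

Let $S=\sum a_l^2$, so that $\frac12\le S\le1$, and define
\[
B=\frac{r^2\Delta(EA)}{4K^2S},\qquad U=EA-|A|^2B .
\]
By \eqref{symbol}, $|B|\lesssim E/\log t$, and $B=\sum E\sigma_le^{i\Theta_l}$ for a symbol $\sigma_l$. Consequently
\[
|\partial_tB|+|\partial_\theta B|\lesssim\tau E,\qquad|\nabla_\eta B|\lesssim KE,\qquad r^2|\Delta B|\lesssim K^2E .
\]
For $t$ within $c\kappa^{-1/2}$ of $[t_l,t_{l+1}]$ we have
\[
A=e^{i\Theta_l}A^\flat,\qquad A^\flat=a_l+a_{l+1}e^{i(\Theta_{l+1}-\Theta_l)},\qquad|A|^2=S+2a_la_{l+1}\cos(\Theta_{l+1}-\Theta_l).
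\]
By \eqref{modes}, a derivative of $A^\flat$ costs $O(\sqrt\kappa)$ in $t$ or $\theta$, and $O(K)$ in $\eta$. This gives the bound for $\nabla U$, and also
\[
r^2\big|\nabla|A|^2\cdot\nabla B\big|\lesssim(\tau\sqrt\kappa+K^2)|A|E\lesssim K^2|A|E .
\]
Moreover $\Delta_\eta|A|^2=(K_l+K_{l+1})^2(S-|A|^2)$. The other terms of \eqref{lap} contribute $O(\kappa+\log^6t)=O(K^2\delta)$ to $r^2\Delta|A|^2$. Hence
\[
r^2\Delta|A|^2=4K^2S+O\big(K^2(|A|+\delta)\big).
\]
The bound for $\Delta U$ now follows from
\[
r^2\Delta U=B\big(4K^2S-r^2\Delta|A|^2\big)-2r^2\nabla|A|^2\cdot\nabla B-|A|^2r^2\Delta B .
\]

Over a distance $h$, the function $\log E$ changes by $O(1)$ and $|A|$ changes by $O(\delta)$. So $\Ec_\inn$ is tempered. Let $x_n\to0$ with $k|\eta|\le2\log t$. Let $\xi_1,\xi_2,\xi_3$ be $\tau(x_n)$ times the increments of $t,\theta,\eta_1$ from $x_n$; in the limit these are orthonormal linear coordinates. For bounded $\xi$ we have $E/E(x_n)\to e^{-\xi_1}$, $\Theta_l-\Theta_l(x_n)\to\xi_2$, and
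\[
A^\flat=A^\flat(x_n)\pm2i\big(\delta a_{l+1}e^{i(\Theta_{l+1}-\Theta_l)}\big)(x_n)\,\xi_3+o(\delta).
\]
Thus every blow-up has the form $e^{-\xi_1}\RE[(c'+c''\xi_3)e^{i\xi_2}]$ with $c',c''\in\C$. If $c'=0$, then $A^\flat(x_n)=o(\delta)$, so $a_{l+1}\to\frac12$ and $|c''|=1$. In either case the blow-up depends on $\xi_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm::main} (ii)]
Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\begin{gather*}
v=\chi\big(k|\eta|/\log t\big)\RE U+\big(1-\chi(k|\eta|)\big)v_\out,\\
\Ec=1_{\{k|\eta|\le2\log t\}}\Ec_\inn+1_{\{k|\eta|\ge1\}}\Ec_\out,\qquad
\varepsilon=\delta^2\big(1+k|\eta|/\log t\big)^{-2}.
\end{gather*}
The function $v$ is smooth on a punctured ball. All its derivatives, as well as $\Ec$, are $O(r^N)$ for every $N$. The function $\varepsilon$ is tempered and tends to $0$.

For $\frac12\le k|\eta|\le3\log t$, the last estimate in \eqref{psi} and the inequality $\kappa\le k$ give
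\[
\Ec_\out/E\approx|\eta|^{-\nu}\tau^{-1/2}t^{-d-7}\exp\big(k^2|\eta|^2+O(k|\eta|)\big).
\]
We have $k^\nu\le t^{d-3}$ and $\tau\lesssim t^3$. So in this range, for large $t$,
\[
\Ec_\out\le\tau^{-3}E\quad\text{if }k|\eta|\le3,\qquad E\le\tau^{-3}\Ec_\out\quad\text{if }k|\eta|\ge\tfrac12\log t .
\]
Also $\tau^{-1}E\le\Ec_\inn\le2E$. Thus each of the two pieces is negligible where it is cut off: there it contributes $o(\Ec)$ to $v$ and $O(\Ec)$ to $r^2\Delta v$. For the same reason $\Ec$ is tempered. By \eqref{outer} and Lemma \ref{Lem::inner},
\[
|v|\lesssim\Ec,\qquad h^2|\Delta v|\lesssim\varepsilon\Ec .
\]
Every blow-up of $v$ relative to $\Ec$ is a convex combination of a blow-up of $\RE U$ and a blow-up of $v_\out$. If the first has positive weight, the combination depends on the rescaled variable $\theta$, because $v_\out$ is independent of $\theta$. Otherwise it is a blow-up of $v_\out$. In neither case is it constant.

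Lemma \ref{Lem::correct} now gives a real, smooth, flat $u\not\equiv0$ with $|\Delta u|\le W|\nabla u|$, where
\[
W=\frac{C\varepsilon}h\approx\frac{\sqrt\kappa\,\log^4t}{r\,(1+k|\eta|/\log t)^2}\lesssim r^{-2}.
\]
Since $r^{-d}dx=dt\,d\theta\,d\eta$, the last relation in \eqref{rel} yields
\[
w_j^d\lesssim\int_j^{j+1}\kappa^{d/2}(\log t)^{4d}\Big(\frac{\log t}k\Big)^{d-2}dt\lesssim j^{-\gamma}(\log j)^{5d}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollaries \ref{Cor::log} and \ref{Cor::forms}]
Note that $\max\{\frac d2-2,d-5\}=\gamma-1\ge0$. Let $\alpha\ge\gamma-1$, and place the origin at a point where $u$ is flat. Splitting $A_j$ according to whether $W\le e^{j/2}$ or not, we find that $\sum j^{\gamma-1}w_j^d<\infty$. If $w_j>\lambda$ for $N$ indices $j>J$, then
\[
\lambda^dN^\gamma\lesssim\sum_{j>J}j^{\gamma-1}w_j^d .
\]
Letting $\lambda\to0$ and then $J\to\infty$, we see that the left side of \eqref{weak} is $0$. So Theorem \ref{Thm::main} (i) applies. If $0\le\alpha<\gamma-1$, the potential in Theorem \ref{Thm::main} (ii) satisfies
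\[
\int_{A_j}W^d\log^\alpha(e+W)\le Cj^{\alpha-\gamma}(\log j)^{5d},
\]
which is summable. This proves Corollary \ref{Cor::log}.

For $d=2n$ we have $\gamma-1=\max\{0,2n-5\}$. The operator $\db\,\db^{*}+\db^{*}\db$ acts on the coefficients of a form as a constant multiple of $\Delta$. A form as in Corollary \ref{Cor::forms} therefore satisfies $\Delta u=\dv F$ with $|F|\lesssim W|u|$, and Corollary \ref{Cor::log} applies. Conversely, let $u$ be the real function of Theorem \ref{Thm::main} (ii). The flat $(0,1)$-form $\omega=\db u$ satisfies $\db\omega=0$, $|\db^{*}\omega|\approx|\Delta u|$ and $|\omega|\approx|\nabla u|$, so it is the required counterexample.
\end{proof}

\end{document}
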